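\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{conjecture}{Berge Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\HFL}{\widehat{HFL}}
\newcommand{\HFK}{\widehat{HFK}}

\title{Thin presentation and the Berge conjecture\\ for infinitely many hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Berge conjecture predicts that a knot in a lens space with an integral $S^3$ surgery is a $0$ or $1$-bridge braid. We prove it under a numerical condition on the homology class of the knot. The condition holds for the untwisted members of Berge's families III, IV and V, and for all of family VI. Hence the conjecture is true in a positive proportion of the classes of hyperbolic Berge knots, and for all knots of genus at most $10$. The proof counts Scharlemann cycles in a thin presentation, extracts from them a core of the lens space, and controls the position of the knot around this core with link Floer homology.

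\smallskip
\noindent\textbf{AMS Classification} 57K10; 57K18, 57K30

\noindent\textbf{Keywords} Dehn surgery, lens space, Berge conjecture, thin presentation, Scharlemann cycle
\end{abstract}

\section{Introduction}

Throughout, $3$-manifolds are orientable and $N(\cdot)$ denotes a regular neighbourhood. A \emph{core} of a lens space is the core of a solid torus of a genus one Heegaard splitting.

Let $K$ be a knot in a lens space $L$ of order $p\ge2$, and suppose that surgery on $K$ along an integral slope $\gamma$ gives $S^3$. We write $K_\gamma\subset S^3$ for the dual knot and $g$ for its genus, and we orient $S^3$ so that $L$ is $+p$ surgery on $K_\gamma$. By the cyclic surgery theorem \cite{CGLS}, every lens space surgery on a non-torus knot arises in this way. The central question is what $K$ can be. The expected answer is Conjecture B in the paper of Deruelle and Matignon \cite{DM}, who approached it through thin presentations.

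\begin{conjecture}[\cite{Be}]
The knot $K$ is a $0$ or $1$-bridge braid in $L$. In particular $K_\gamma$ is a Berge knot.
\end{conjecture}

The knot $K$ generates $H_1(L)$. So the two cores of $L$ are homologous to $\pm d_1[K]$ and $\pm d_2[K]$, for integers
\[1\le d_1\le d_2\le p/2 .\]
The linking form gives $d_1d_2\equiv\pm1\pmod p$. If $k\equiv\pm d_1$ or $\pm d_2\pmod p$, we call $(p,k)$ a \emph{parameter} of $K$; parameters with the same $p,d_1,d_2$ are identified. Greene \cite{Gr} proved that some Berge knot has the same parameter and the same knot Floer homology as $K_\gamma$, hence the same genus. What remains of the conjecture is to show, for each parameter in Berge's list, that no other knot has this parameter.

The conjecture is known when $K_\gamma$ is not hyperbolic \cite{Mo,BL}, and when it has tunnel number one \cite{LMP}. Without any assumption on the type of the knot, Baker \cite{Ba} proved it for $p\ge4g-1$, and Schmalian and Sivek \cite{SS} for $g\le5$ (see also Guo \cite{Gu}). To our knowledge, the only parameters of hyperbolic knots settled so far are $(18,5)$ and $(19,7)$, which both belong to the $(-2,3,7)$-pretzel knot.

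Our main result is stated in terms of the integer
\[m=p-2g+1 .\]

\begin{theorem}\label{main}
Suppose that $d_1<m$, and that either $d_2<m$ or $d_2\le2m-6$. Then $K$ is a $0$ or $1$-bridge braid in $L$.
\end{theorem}

Baker's hypothesis reads $m>p/2$, so his result on lens space surgeries is contained in the case $d_2<m$. The proof of that case is elementary. But Theorem \ref{main} also applies when $m$ is only of the order of $\sqrt p$, and this gives two-parameter families.

\begin{theorem}\label{families}
Let $\varepsilon=\pm1$, $k\ge5$, $e\ge2$ and $A\ge2$ be integers. The Berge conjecture holds for every knot with one of the following parameters $(p,k)$:
\begin{itemize}
\item[\rm(III)] $k+\varepsilon=Ae$ with $A$ odd, and $p=(2k-\varepsilon)e$;
\item[\rm(IV)] $2k+\varepsilon=Ae$, and $p=(k-\varepsilon)e$;
\item[\rm(V)] $k+\varepsilon=Ae$ with $e$ odd, and $p=(k+\varepsilon)e$;
\item[\rm(VI)] $k+\varepsilon=2e$ with $e$ odd, and $p\equiv\pm(k+\varepsilon)e\pmod{k^2}$.
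\end{itemize}
\end{theorem}

Berge's families III, IV and V are obtained from the first three lines by replacing $p$ with any positive integer congruent to $\pm p$ modulo $k^2$; this amounts to reflecting and twisting a solid torus which contains $K_\gamma$. The last line contains his family VI.

\begin{corollary}\label{cor}
\begin{itemize}
\item[\rm(i)] Among the parameters $(p,k)$ of hyperbolic Berge knots with $p\le n$, the proportion for which the Berge conjecture holds is bounded away from zero as $n\to\infty$.
\item[\rm(ii)] The Berge conjecture holds if $g\le10$. It holds if $p\le38$, except possibly for the parameter $(31,12)$.
\end{itemize}
\end{corollary}

We do not prove the whole conjecture. The hypothesis of Theorem \ref{main} fails for most knots in families VII and VIII and in the sporadic families, and for most twisted members of families III--V.

Here is the idea of the proof. A thin presentation of $K$ gives a Heegaard torus which meets a Seifert surface $F$ of $K_\gamma$ in essential arcs. The intersection graph has at least $m$ Scharlemann cycles. This count refines the Euler characteristic argument of \cite{MS} and \cite[Section 6]{DM}, by ordering the labels in the manner of Duncan and Howie \cite{DH}. Baker uses the same graph to make $K$ thinner. We use it instead to find a \emph{core} $c$ of $L$ which meets $F$ in only $d_1$ or $d_2$ points. We can then work in the solid torus $L-N(c)$, whose meridian disk is planar. When $c$ meets $F$ in fewer than $m$ points, a second count and an outermost argument like Gabai's \cite{Ga89} finish the proof. Otherwise the Scharlemann cycles provide many parallel arcs in $F$. These arcs determine the extreme part of the link Floer homology of $K\cup c$, and this lets us adapt the width argument of Hedden \cite{He} and Rasmussen \cite{Ra}.

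Section 2 fixes the notation. Section 3 counts Scharlemann cycles, and Section 4 produces the core and the parallel arcs. In Section 5 we show that $K$ crosses a meridian disk of $L-N(c)$ always in the same direction. Theorem \ref{main} is proved in Section 6, and its consequences in Section 7.

\section{Preliminaries}

By \cite{Mo,BL} we may assume that the exterior $M$ of $K$ is hyperbolic. We also assume $m\ge2$, which follows from $d_1<m$.

Let $F\subset M$ be a minimal genus Seifert surface for $K_\gamma$. It is incompressible and $\partial$-incompressible, and
\[\chi(F)=m-p .\]
An intersection is \emph{coherent} if all its points have the same sign. Thus each meridian of $K$ meets $F$ coherently in $p$ points. The \emph{degree} of an oriented closed curve in $M$ is its algebraic intersection number with $F$. A curve of degree $j$ is homologous in $L$ to $\pm j[K]$, the sign being independent of the curve.

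We use two ways of recognizing a Berge knot. An arc in a solid torus is \emph{trivial} if it is parallel into the boundary.

\begin{theorem}\label{recog}
The knot $K$ is a $0$ or $1$-bridge braid in each of the following cases:
\begin{itemize}
\item[\rm(i)] some Heegaard torus cuts $K$ into two trivial arcs \cite[Theorem 2]{Be};
\item[\rm(ii)] $K_\gamma$ has tunnel number one \cite{LMP}.
\end{itemize}
\end{theorem}

In (ii), Li, Moriah and Pinsky prove that $K_\gamma$ is doubly primitive. That $p$ is a doubly primitive slope then follows from \cite[Theorem 10]{BDH}.

\subsection*{Intersection graphs}

Let $P\subset L$ be a compact orientable surface, transverse to $K$ and $F$, with $\partial P\subset\operatorname{int}M$. Suppose that $P$ meets $K$ in $t\ge1$ points, its \emph{vertices}. We label them $1,\dots,t$ in order along $K$; they cut $K$ into \emph{segments}. The labels $1,\dots,t$ appear $p$ times in succession along $\partial F$.

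An arc of $F\cap P$ is an \emph{edge} if both its ends lie on $\partial F$, and a \emph{ghost} if exactly one does. Since $F$ and $P$ are oriented, we have the \emph{parity rule}: an edge joins two vertices at which $K$ crosses $P$ in opposite directions.

The \emph{faces} are the components of $F$ cut along the edges. A face is \emph{clean} if it misses $\partial P$. The boundary of a clean face alternates between edges and \emph{corners}, and each corner runs along one segment in the direction of $K$. Consider a clean disk face whose $n$ corners all run along the same segment. It is a \emph{monogon} if $n=1$, and a \emph{Scharlemann face} of length $n$ if $n\ge2$.

\begin{lemma}\label{summand}
Let $P$ be a sphere or a disk, and let $f$ be a Scharlemann face of length $n$ on a segment $x$, with interior disjoint from $P$. Then $\Z/n$ is a free factor of the fundamental group of any closed $3$-manifold containing $N(P\cup x\cup f)$. For two such faces $f,f'$ on distinct segments $x,x'$, the same holds for $\Z/n*\Z/n'$ and $N(P\cup x\cup f\cup x'\cup f')$.
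\end{lemma}

\begin{proof}
These are the fundamental groups of the neighbourhoods. Their first homology is finite, so their boundaries consist of spheres.
\end{proof}

\section{Counting Scharlemann cycles}

\begin{lemma}\label{count}
Let $s$ be the total number of monogons and Scharlemann faces.
\begin{itemize}
\item[\rm(i)] We have $s\ge m-|\partial P\cap F|$.
\item[\rm(ii)] If some vertex meets no ghost, then $s\ge m-r$, where $r$ is the number of faces which are not clean.
\end{itemize}
\end{lemma}

\begin{proof}
If $t=1$ there are $p\ge m$ ghosts and nothing to prove, so let $t\ge2$. Give the boundary of each face $f$ its induced orientation. Let $a(f)$ be the number of edges in $\partial f$ which \emph{ascend}, that is, go from a smaller label to a larger one. By the parity rule, each edge ascends on exactly one of its two sides. Let $b(f)$ be the number of times $\partial f$ runs along the segment $(t,1)$, and put
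\[\iota(f)=\chi(f)-a(f)+b(f).\]
Then $\sum_f\iota(f)=\chi(F)+p=m$.

Suppose that $f$ is clean, and consider one component of $\partial f$. The edges before and after a corner $(t,1)$ both ascend. So if some but not all of its corners are $(t,1)$, this component contributes more to $a(f)$ than to $b(f)$. If all its corners are $(t,1)$, the contributions are equal. If none is, the contributions are equal only when no edge ascends. In that case each corner raises the label by one and each edge lowers it, so each edge lowers it by exactly one, and all the corners lie on one segment. Therefore $\iota(f)=1$ for monogons and Scharlemann faces, and $\iota(f)\le0$ for the other clean faces.

Suppose now that $f$ contains $j\ge1$ points of $\partial P$. Each end of a passage along $(t,1)$ is an end of a ghost or of an ascending edge. So $2b(f)\le2a(f)+j$, and $\iota(f)\le1+\lfloor j/2\rfloor\le j$. This proves (i).

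For (ii), give the label $t$ to the vertex without ghosts. Each passage along $(t,1)$ is then preceded by an ascending edge. So $b(f)\le a(f)$ and $\iota(f)\le1$ for every face.
\end{proof}

\begin{lemma}\label{one}
A sphere or disk $P\subset L$ has at most one Scharlemann face with interior disjoint from $P$.
\end{lemma}

\begin{proof}
We have $\pi_1(L)=\Z/p$. By Lemma \ref{summand}, all such faces lie on the same segment and have length $p$. But a segment carries only $p$ corners.
\end{proof}

\begin{proposition}\label{thin}
After an isotopy of $F$, there is a Heegaard torus $T$ meeting $K$ such that every arc and every closed curve of $F\cap T$ is essential in $F$. It has at least $m$ Scharlemann faces, and their interiors are disjoint from $T$.
\end{proposition}

\begin{proof}
Take a thin presentation of $K$ with respect to the Heegaard tori of $L$. Since $M$ is hyperbolic, $K$ does not lie on such a torus. So Gabai's argument \cite[Lemma 4.4]{Ga87} gives a level torus $T$ meeting $K$ whose edges are all essential in $F$; see \cite{Ri} and \cite[Section 2.3]{Ba} for this setting.

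We first note that no sphere meeting $K$ can have all its edges essential in $F$. Otherwise, compress it repeatedly along innermost disks of $F$, keeping each time a component which meets $K$. We reach a sphere with no monogons and with no closed curves of intersection inessential in $F$. It has at least $m\ge2$ Scharlemann faces by Lemma \ref{count}, contrary to Lemma \ref{one}.

Now suppose that a closed curve of $F\cap T$ bounds an innermost disk in $F$. If it also bounds a disk in $T-K$, we remove it by an isotopy of $F$. If not, compressing $T$ along the innermost disk produces a sphere of the kind just excluded. So we may assume that there are no such curves. The last assertion follows from Lemma \ref{count}.
\end{proof}

\section{Cores and parallel arcs}

Let $\mu\subset\partial M$ be a meridian of $K$, and number the points of $\mu\cap F$ in order by $\Z/p$. A \emph{chord} is a properly embedded arc $E\subset F$ with both ends on $\mu$. Write its ends as $a$ and $a+d$, where $0<d\le p/2$. The \emph{loop} of $E$ is the union of $E$ with the arc $[a,a+d]$ of $\mu$, pushed into the interior of $M$. After a small perturbation it meets $F$ coherently in $d$ points. So if the loop is a core of $L$, then $d$ is the number $d_1$ or $d_2$ attached to that core.

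\begin{lemma}\label{core}
Let $V\subset L$ be a Heegaard solid torus, and let $f_1,\dots,f_r$ be Scharlemann faces of $\partial V$ contained in $V$, with $r\ge1$.
\begin{itemize}
\item[\rm(i)] They all lie on the same segment $x$, and $x$ is trivial in $V$.
\item[\rm(ii)] Let $\mu$ be a meridian of $x$. Each $f_j$ contains a chord $E_j$ whose loop is isotopic to the core of $V$. These chords are parallel in $V-N(x)$: they are spanning arcs of a rectangle with two opposite sides on $\mu$.
\end{itemize}
\end{lemma}

The rectangle in (ii) may meet the other arcs of $K\cap V$.

\begin{proof}
(i) By Lemma \ref{summand}, the edges of $f_j$ do not lie in a disk of $\partial V$. Suppose that two of the faces lie on distinct segments. Their edges form disjoint connected graphs in $\partial V$, each containing an essential cycle. So some essential curve of $\partial V$ misses both graphs. Dehn filling $V$ along this curve gives a manifold with cyclic fundamental group in which both graphs lie on one sphere. This contradicts Lemma \ref{summand}.

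Put $W=V-N(x)$. Cutting $W$ along $f_1$ gives a manifold $V'$ bounded by a torus, which we push into the interior of $V$. The group $H_1(V-V',\partial V)$ is finite cyclic, so $V'$ does not lie in a ball. As $\partial V'$ compresses in $V$, it follows that $V'$ is a solid torus. Hence $W$ is a handlebody, and an arc in a solid torus with handlebody exterior is trivial \cite{Go}.

(ii) Let $D_0$ be a meridian disk of $V$ disjoint from $x$, meeting the $f_j$ only in arcs. We $\partial$-compress the family $\{f_j\}$ along an outermost arc of $D_0$, discard any disk without corners, and repeat. These operations do not affect the corners. At the end the disks lie in the solid torus $W-N(D_0)$, of which $\mu$ is a longitude, and they meet $\mu$ coherently. So each has exactly one corner.

Consider the first step at which a disk $S$ with two corners is cut into disks $S_1,S_2$ with one corner each. Just before this step, each $f_j$ has a descendant $f_j'$ with at least two corners. Disks with corners are non-separating, so they represent primitive classes in $H_2(W,\partial W)$. Since $[S]=[S_1]+[S_2]$, the disks $S_1$ and $S_2$ are not parallel. Thus $S,S_1,S_2$ form a maximal system of disjoint, non-parallel essential disks in the genus two handlebody $W$. Each $f'_j$ can be made disjoint from this system, so it is parallel to one of its members. Counting corners, it is parallel to $S$.

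The disk $f'_j$ is a subdisk of $f_j$ with half-disks attached along its boundary. Let $E_j$ be a chord in this subdisk joining its two corners. The $f_j'$ are parallel and meet $\mu$ coherently, so the $E_j$ are parallel. Finally, joining the two corners of $f_j'$ by a strip through $N(x)$ gives a M\"obius band properly embedded in $V$, whose core is isotopic to the loop of $E_j$. The core of a properly embedded M\"obius band in a solid torus is isotopic to the core of the solid torus.
\end{proof}

A \emph{band of width $\omega$} is a rectangle $\Omega\subset M$ which meets $\partial M$ in two opposite sides, both on a meridian $\mu$, and meets $F$ in $\omega$ chords joining these sides. Its \emph{loop} is the loop of any of these chords. Note that a band is disjoint from $K$.

\begin{proposition}\label{band}
Let $T$ be as in Proposition \ref{thin}. Suppose that one side $V$ of $T$ contains at least $m$ Scharlemann faces, and that the number $d\in\{d_1,d_2\}$ attached to its core satisfies $m\le d\le2m-6$. Then there is a band of width $\omega>(d-m)/2$ whose loop is isotopic to the core of $V$.
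\end{proposition}

\begin{proof}
Put $\omega=\lfloor m/2\rfloor-1$. Then
\[2\omega\le m-2,\qquad d\le4\omega,\qquad d-m<2\omega .\]
Take the chords $E_j$ of Lemma \ref{core}. Their loops are homologous in $L$, so we may write their ends as $a_j$ and $a_j+d$, with all the $a_j$ on one side of the rectangle. The two sides are disjoint, so the $a_j$ lie among $d$ consecutive points of $\mu\cap F$. These points are covered by $2\omega<m$ pairs $\{i,i+\omega\}$. Hence two of the $a_j$ differ by $\omega$.

Take the rectangle between the two corresponding chords, and push both chords slightly to the positive side of $F$. We get a rectangle $\Omega\subset\operatorname{int}V-\operatorname{int}N(x)$ whose boundary meets $F$ in $2\omega$ points, $\omega$ on each side lying in $\mu$. Among the rectangles in this region with the same boundary, choose $\Omega$ to minimize $|\Omega\cap K|$, and then the number of components of $\Omega\cap F$.

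A closed curve or an edge of $\Omega\cap F$ which is inessential in $F$ cuts off a disk of $F$. This disk misses $T$, because every component of $F\cap T$ is essential in $F$ and disjoint from $\Omega$. So it lies in $V$. By minimality, no clean disk face contains a closed curve of $\Omega\cap F$. There is no monogon either: its corner would lie on an arc of $K\cap V$ other than $x$, and pushing $\Omega$ across it would reduce $|\Omega\cap K|$.

Suppose that $\Omega$ meets $K$, and shrink it slightly so that its boundary lies in $\operatorname{int}M$. By Lemma \ref{count}(i) it has at least $m-2\omega\ge2$ Scharlemann faces, contrary to Lemma \ref{one}. Hence $\Omega\subset M$. Each side of $\Omega$ meets $F$ coherently, so the arcs of $\Omega\cap F$ join the two sides. Closed curves are removed using the incompressibility of $F$.
\end{proof}

\section{Geometric intersection with a meridian disk}

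In this section $c\subset M$ is a core of $L$ which meets $F$ coherently in $d\le p/2$ points. We say that $K$ is \emph{coherent about $c$} if it meets some meridian disk of the solid torus $L-N(c)$ coherently.

\begin{proposition}\label{small}
If $d<m$, then $K$ is coherent about $c$.
\end{proposition}

\begin{proof}
Choose a meridian disk $D$ whose boundary meets the $d$ curves of $F\cap\partial N(c)$ coherently. Minimize $|D\cap K|$, and then the number of components of $D\cap F$. There are no monogons, and the interior of each clean disk face misses $D$.

All the ghosts end at vertices of the same sign. So if both signs occur, some vertex meets no ghost. Each disk of $F\cap N(c)$ lies in a single face, so at most $d$ faces are not clean. Lemma \ref{count}(ii) then gives a Scharlemann face of $D$ inside the solid torus $L-N(c)$. This contradicts Lemma \ref{summand}.
\end{proof}

The rest of the section proves the following extension.

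\begin{proposition}\label{floer}
If $c$ is the loop of a band of width $\omega>(d-m)/2$, then $K$ is coherent about $c$.
\end{proposition}

\subsection*{A three-component link}

Orient $K$ as the boundary of $F$. In the exterior of any link containing $K$, let $\theta$ be the cohomology class dual to $F$. It takes the value $p$ on the meridian of $K$ and vanishes on the other meridians. We write $\|\cdot\|$ for the Thurston norm.

\begin{lemma}\label{link}
There is a knot $c'\subset M-c$, meeting $F$ positively in $p-d$ points, with the following property. In the exterior $X$ of $K\cup c\cup c'$, let $\rho$ be the class with values $0,1,1$ on the meridians of $K,c,c'$. Then $\|\rho\|\le1$, and there is an integer $j$ such that
\[|j|\ge\omega\qquad\text{and}\qquad\|\theta-j\rho\|\le2p-m-\omega .\]
\end{lemma}

\begin{proof}
Let $\Omega$ be the band. Its sides $I$ and $I'$ contain the points $1,\dots,\omega$ and $d+1,\dots,d+\omega$ of $\mu\cap F$. Let $J$ be the arc of $\mu$ from the top of $I$ to the bottom of $I'$, and $J'$ the arc from the top of $I'$ to the bottom of $I$.

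Let $B$ be a regular neighbourhood of $\mu\cup\Omega$ in $M$, and let $H$ be the closure of $M-B$. The frontier of $B$ is a twice-punctured torus. The surface $F$ meets $B$ in $p-\omega$ disks, and meets the frontier in $p$ arcs. Thus
\[\chi(F\cap H)=m-p+\omega .\]

Place $c$ on the frontier, running parallel to $J$ and then along a diagonal of $\Omega$ on one side of $\Omega$. Let $c'$ run parallel to $J'$ and then along the other diagonal, on the other side of $\Omega$. Each of the $p$ arcs meets $c\cup c'$ once; $d$ of them meet $c$, and $p-d$ meet $c'$.

The oriented boundary of $\Omega$ runs along $\mu$ in opposite directions on $I$ and $I'$. So the normal to $\Omega$ points in opposite directions along $K$ on $I$ and $I'$. It follows that $c\cup c'$ cuts the frontier into two pairs of pants $R_+$ and $R_-$, each bounded by $c$, $c'$ and a meridian of $K$. The two half-disks of $B$ transverse to $J$ and to $J'$ are product disks. They cut $B$ into a ball and each of $R_\pm$ into a disk. So $B$ is a product from $R_-$ to $R_+$. The surface $R_+$ is dual to $\pm\rho$, whence $\|\rho\|\le1$.

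On each of $R_\pm$, the boundary of $F\cap H$ consists of $d$ arcs from the meridian to $c$, and $p-d$ arcs from the meridian to $c'$. Such a system of arcs in a pair of pants is unique up to isotopy. We can therefore extend $F\cap H$ across the product $B$ by $p$ rectangles. This gives an oriented surface in $X$ with Euler characteristic $m-2p+\omega$, and with no sphere or disk components. Its class agrees with $\theta$ on $H$, so it equals $\theta-j\rho$ for some integer $j$.

Finally, a norm-minimizing surface for $\theta$ may be taken with $p$ meridional boundary components on $c\cup c'$. Capping them off gives a Seifert surface for $K_\gamma$, so $\|\theta\|\ge2p-m$. The triangle inequality gives $|j|\ge\omega$.
\end{proof}

\subsection*{Link Floer homology}

We work over $\FF=\Z/2$, and recall the facts we need from \cite{OS,Ni,Ze}. Let $\mathcal L=\bigcup K_i$ be an oriented link in $L$, with meridians $\mu_i$. The group $\HFL(\mathcal L)$ has rational Alexander gradings $A_i$, normalized so that its support is symmetric about the origin. A cohomology class $h$ of the exterior defines the grading $\sum h(\mu_i)A_i$, which we also denote by $h$. Thus $\theta=pA_K$ and $\rho=A_c+A_{c'}$.

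\begin{itemize}
\item[(F1)] There is a differential on $\HFL(\mathcal L)\otimes\FF[U_i,V_i]$ which vanishes when all the variables are zero. A term in which $U_i$ and $V_i$ have exponents $a_i$ and $b_i$ changes the grading $A_i$ of a generator by $a_i-b_i$.

\item[(F2)] Setting $(U_j,V_j)=(0,1)$ and the other variables to zero gives a complex with homology $\HFL(\mathcal L-K_j)\otimes\FF^2$, in which $A_i$ becomes $A_i-\frac12\operatorname{lk}(K_i,K_j)$. The same holds for $(U_j,V_j)=(1,0)$, with $A_i+\frac12\operatorname{lk}(K_i,K_j)$. This can be iterated; removing the last component gives $\widehat{HF}(L)$, with no further factor $\FF^2$.

\item[(F3)] If the exterior is irreducible and is not a solid torus, the maximum of $2|h|$ on the support of $\HFL(\mathcal L)$ is $\|h\|+\sum|h(\mu_i)|$ \cite{Ni}.

\item[(F4)] Since $p\ge2g$, we have $\dim\HFK(K)=p=\dim\widehat{HF}(L)$ \cite{He,Ra}.
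\end{itemize}

Here $\operatorname{lk}(K,c)=d/p$ and $\operatorname{lk}(K,c')=(p-d)/p$. In particular our links have irreducible exteriors. Puncturing $F$ and using (F3), we get
\begin{equation}\label{width}
2|\theta|\le2p+d-m\ \text{ on }\HFL(K\cup c),\qquad
2|\theta|\le3p-d-m\ \text{ on }\HFL(K\cup c').
\end{equation}
Below, a subscript denotes a value of $\theta$. The next lemma says that nothing cancels in the top gradings when $c$ is removed.

\begin{lemma}\label{top}
If $\theta_0\ge p$, then $\dim\HFL(K\cup c)_{\theta_0}=2\dim\HFK(K)_{\theta_0-d/2}$.
\end{lemma}

\begin{proof}
Write $\theta_0=\frac12(2p+d-m)-s$. Then $s\le(d-m)/2<\omega\le d\le p-d$. Put
\[\theta_1=\theta_0+\tfrac12(p-d)=\tfrac12(3p-m)-s,\qquad G=\HFL(K\cup c\cup c')_{\theta_1}.\]
Set the variables of $K$ to zero, and write $U,V$ and $U',V'$ for those of $c$ and $c'$. By (F2),
\[\dim G\ \ge\ 2\dim\HFL(K\cup c)_{\theta_0}\ \ge\ 4\dim\HFK(K)_{\theta_0-d/2}.\]
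The last number is the dimension of the homology of $G$ for $U=U'=0$ and $V=V'=1$. So it suffices to show that the differential $\partial_0$ on $G[V,V']$, obtained by setting $U=U'=0$, is zero.

\emph{The range of $\rho$.} By (F3) and Lemma \ref{link}, on $G$ we have
\[|\rho|\le\tfrac32\qquad\text{and}\qquad 2|\theta_1-j\rho|\le3p-m-\omega+2|j| .\]
If $\rho=-\frac32\operatorname{sign}(j)$, the second inequality gives $2s\ge\omega+|j|\ge2\omega$, which is false. So $\rho$ lies in a half-open interval of length three. The complex splits according to $\rho$ modulo $\Z$. We may therefore assume that $G=G_0\oplus G_1\oplus G_2$, where $\rho$ takes three consecutive values in increasing order.

\emph{The variables $U,U'$.} Set $V=V'=0$. The differential is then $U\Phi+U'\Phi'$ plus quadratic terms from $G_0$ to $G_2$, where $\Phi$ and $\Phi'$ map $G_i$ to $G_{i+1}$. For $(U,U')=(1,0)$ and $(0,1)$ its homology is given by
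\[\HFL(K\cup c')_{\theta_1+d/2}\qquad\text{and}\qquad\HFL(K\cup c)_{\theta_1+(p-d)/2}\]
respectively. Both groups vanish by \eqref{width}, as $s<d$ and $s<p-d$. Filtering by $A_{c'}$, we see that the complex is also acyclic at $(1,1)$. Rescaling by means of the gradings $A_c$ and $A_{c'}$, it is acyclic at every non-zero point $(U,U')$ over the algebraic closure of $\FF$.

So for every $n$ we have an exact complex of vector bundles on the projective line,
\[\bigl(G_0\otimes\mathcal O(n-1)\bigr)\oplus\bigl(G_1\otimes\mathcal O(n)\bigr)\oplus\bigl(G_2\otimes\mathcal O(n+1)\bigr),\]
and its hypercohomology vanishes. Recall that $\mathcal O(-1)$ has no cohomology. For $n=0$, the groups $H^0$ show that $(\Phi,\Phi')\colon G_1\to G_2\oplus G_2$ is an isomorphism. For $n=-2$, the groups $H^1$ show that $\Phi+\Phi'\colon G_0\oplus G_0\to G_1$ is an isomorphism. Hence $G$ is generated by $G_0$ under $\Phi$ and $\Phi'$.

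\emph{The variables $V,V'$.} The differential $\partial_0$ lowers $\rho$, so it vanishes on $G_0$. The coefficients of $U$ and $U'$ in the full differential are endomorphisms of $G[V,V']$. They commute with $\partial_0$, because the full differential has square zero, and they reduce to $\Phi$ and $\Phi'$ modulo $(V,V')$. So the cycles of $\partial_0$ form a graded submodule which maps onto $G$ modulo $(V,V')$. By the graded Nakayama lemma, this submodule is all of $G[V,V']$.
\end{proof}

The group $\HFK(c)$ of a core is supported in $|A_c|\le(p-1)/2p$. Put
\[\alpha=\frac{p-1+d}{2p}.\]
By (F2), if we remove $K$ from $K\cup c$ in either way, the resulting homology is supported in $|A_c|\le\alpha$.

\begin{lemma}\label{range}
If $\theta_0\ge p$, then $\HFL(K\cup c)_{\theta_0}$ is supported in $|A_c|\le\alpha$.
\end{lemma}

\begin{proof}
In the complex of $K\cup c$ set $(U_c,V_c)=(0,1)$. Let $C^+$ and $C^-$ be obtained by further setting $(U_K,V_K)=(1,0)$ and $(0,1)$ respectively. Both are filtered by $A_c$, which the differential does not increase, and the associated graded homology is supported in $[-\alpha,\alpha]$. So a cycle of filtration level less than $-\alpha$ is a boundary, and every homology class has a representative of level at most $\alpha$.

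Both complexes split according to $\theta$ modulo $p$. By \eqref{width}, no generator has $\theta\ge\theta_0+p$. Hence $C_0=\HFL(K\cup c)_{\theta_0}$ is a subcomplex of $C^+$ and a quotient complex of $C^-$. Its differential is zero by Lemma \ref{top}. By (F4), the spectral sequences of the filtrations by $\theta$ collapse at $\HFK(K)\otimes\FF^2$. So $C_0\to H_*(C^+)$ is injective and $H_*(C^-)\to C_0$ is surjective. The first fact gives $A_c\ge-\alpha$ on $C_0$, and the second gives $A_c\le\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{floer}]
Suppose that $\HFL(K\cup c)$ is non-zero in some grading $A_c=a$ with $|a|>\alpha$. Set $U_c=V_c=0$, and let $Q$ be a non-zero summand with $A_c=a$ and with $\theta$ fixed modulo $p$. By Lemma \ref{range} and symmetry, $|\theta|<p$ on $Q$. So $Q=Q_0\oplus Q_1$ occupies at most two values of $\theta$, which differ by $p$.

The linear part of the differential is $U_K\Phi+V_K\Psi$, with $\Phi\colon Q_0\to Q_1$ and $\Psi\colon Q_1\to Q_0$. All the other terms are divisible by $U_KV_K$. Since $|a|>\alpha$, the complex is acyclic at $(U_K,V_K)=(1,0)$ and $(0,1)$. So $\Phi$ and $\Psi$ are isomorphisms. But the coefficient of $U_KV_K$ in the square of the differential is $\Phi\Psi+\Psi\Phi$, which is then non-zero. This is a contradiction.

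Thus $|A_c|\le\alpha$ on $\HFL(K\cup c)$, and (F3) gives $\|pA_c\|\le d-1$. The class $pA_c$ is dual to a punctured meridian disk of $L-N(c)$. Take a norm-minimizing surface with one boundary component on $\partial N(c)$ and $d$ coherently oriented meridians of $K$, and discard its closed components. It is connected, because the meridian of $K$ has infinite order in homology. Its Euler characteristic is at least $1-d$, so it is planar. It extends to the required disk.
\end{proof}

\section{Proof of Theorem 1.1}

Let $T$ be the torus of Proposition \ref{thin}, and let $V_1,V_2$ be its sides, corresponding to $d_1,d_2$. If $V_i$ contains a Scharlemann face and $d_i<m$, we apply Lemma \ref{core} and Proposition \ref{small}. Otherwise all the Scharlemann faces lie in $V_2$ and $m\le d_2\le2m-6$, and we apply Propositions \ref{band} and \ref{floer}. In both cases we obtain a core $c$, meeting $F$ coherently in $d\in\{d_1,d_2\}$ points, such that $d<2m$ and $K$ is coherent about $c$.

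\subsection*{Fans}

Let $D$ be a disk which meets $K$ coherently and non-trivially. By the parity rule, each vertex is joined to $\partial D$ by $p$ ghosts, which cut $D$ into $p$ sectors. Among all sectors of all vertices, choose one containing as many vertices as possible, and let $v$ be its apex. It contains every vertex other than $v$: a vertex outside it would have a sector containing both it and $v$. We call the complement of this sector a \emph{fan}. It is a disk containing $v$ and its $p$ ghosts, and no other vertex. It meets $\partial D$ in an arc, its \emph{base}.

Let $N$ be a Heegaard solid torus which meets $K$ in one trivial arc. We say that $F$ is \emph{adapted} to $N$ if $F\cap\partial N$ consists of $p$ edges and no closed curves, and no face in $N$ is a monogon. We then put $u=\chi(F\cap N)$.

\begin{claim}\label{adapted}
The surface $F$ is adapted to a solid torus $N$ isotopic to $N(c)$, with $u=d$.
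\end{claim}

\begin{proof}
Let $D$ be a meridian disk of $L-N(c)$ meeting $K$ coherently, with $\partial D$ meeting $F$ coherently. No arc of $F\cap D$ has both ends on $\partial D$. Closed curves of $F\cap D$ enclose no vertex, and can be removed. Let $N$ be the union of $N(c)$ with a neighbourhood of a fan of $D$. Then $F\cap N$ consists of the $d$ disks of $F\cap N(c)$, with the $p$ ghosts of the fan attached as arms. The base of the fan meets these disks in cyclic order. So each has at least $\lfloor p/d\rfloor\ge2$ corners.
\end{proof}

\begin{claim}\label{done}
If $F$ is adapted to $N$ and $u<m$, then $K$ is a $0$ or $1$-bridge braid.
\end{claim}

\begin{proof}
The part of $F$ outside $N$ has Euler characteristic $\chi(F)+p-u=m-u>0$. So it contains a monogon or a Scharlemann face. In both cases the arc $K-N$ is trivial in $L-N$, in the second by Lemma \ref{core}(i). We conclude by Theorem \ref{recog}(i).
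\end{proof}

With Proposition \ref{small}, these claims prove:
\begin{itemize}
\item[$(*)$] \emph{if a core meets $F$ coherently in $d_i<m$ points, then $K$ is a $0$ or $1$-bridge braid.}
\end{itemize}
In particular the theorem is proved when $d_2<m$.

\subsection*{The case $m\le d<2m$}

Now $d=d_2$. Fix $N$ as in Claim \ref{adapted}, and let $V$ be the closure of $L-N$. Its core corresponds to $d_1$. The solid torus $V$ has a meridian disk which meets the arc $K\cap V$ coherently. Let $t$ be the least number of vertices of such a disk. If $t=0$, then $K\cap V$ lies in a ball; it has no local knot because $M$ is hyperbolic, so it is trivial and Theorem \ref{recog}(i) applies. So let $t\ge1$.

By Claim \ref{done}, we may assume that $u\ge m$ for every adapted surface isotopic to $F$. Choose such a surface, still denoted $F$, and a coherent meridian disk $D$ with $t$ vertices, so as to minimize $u$ and then $|F\cap\partial D|$. As before we remove the closed curves of $F\cap D$. We have $m\le u<2m$, and $N$ contains at least $u$ Scharlemann faces.

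\begin{claim}\label{noarc}
No arc of $F\cap D$ cuts off from $D$ a disk without vertices.
\end{claim}

\begin{proof}
We first show that the edges cut $\partial N\cap M$ into disks. Let $f\subset N$ be a Scharlemann face, of length $n$. Since there are at least two such faces, $n<p$. By Lemma \ref{summand} the edges of $f$ do not lie in a disk of $\partial N$. So if some complementary region is not a disk, there is an essential curve $\beta\subset\partial N$ disjoint from $F$ and $K$. By Lemma \ref{summand}, Dehn filling $N$ along $\beta$ gives a manifold with fundamental group $\Z/n$. Hence $\beta$ is homologous to $\pm n$ times the core of $N$. But $\beta$ has degree zero, so it is null-homologous in $L$. Thus $p$ divides $n$, which is impossible.

Now suppose that an arc of $F\cap D$ cuts off an outermost disk $\Delta$ without vertices. The arc $\Delta\cap\partial N$ meets $F$ from the same side at its two ends. If these ends lie on the same edge, the arc cobounds a bigon with that edge, and an isotopy of $D$ reduces $|F\cap\partial D|$. If they lie on distinct edges, push $F$ across $\Delta$. This replaces two edges by two edges and attaches a band to $F\cap N$. So $F$ remains adapted and $u$ decreases. Both cases contradict minimality.
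\end{proof}

Let $\Sigma$ be a fan of $D$, with base $\sigma$. By Claim \ref{noarc}, $\Sigma\cap F$ consists of the $p$ ghosts alone. So $\sigma$ crosses the edges of $\partial N$ exactly $p$ times, coherently. Let $\nu$ be the number of distinct edges which it crosses.

Put $N'=N\cup N(\Sigma)$. The Heegaard torus $\partial N'$ cuts $K$ into four segments $x,y,x',y'$, where $x=K\cap N$, the segment $x'$ is the new arc in $N'$, and $y,y'$ lie outside $N'$. It has $2p$ edges, of which exactly $p-\nu$ join the two ends of $x$. We still have $\chi(F\cap N')=u$, and no monogon in $N'$. The part of $F$ outside $N'$ has Euler characteristic $m+p-u$.

A face outside $N'$ with corners on both $y$ and $y'$ has an edge joining the two ends of $x$. So there are at most $p-\nu$ such faces. Hence there are at least
\[m-u+\nu\]
monogons and Scharlemann faces outside $N'$. We consider three cases.

\medskip\noindent\emph{Case 1: there is a monogon outside $N'$.} Say that its corner lies on $y$. Its edge consists of part of an edge of $\partial N$, followed by a copy of a ghost $\tau$ of $\Sigma$. Isotope $y$ across the monogon onto $\tau$, sliding its endpoint along $\partial N$. Then push $\tau$ off $D$, towards $y'$. The resulting arc is properly isotopic to $K\cap V$, and meets $D$ only at the vertices lying on $y'$. This contradicts the minimality of $t$.

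\medskip\noindent\emph{Case 2: there is a Scharlemann face outside $N'$.} Lemma \ref{core} gives a core of $L-N'$ which meets $F$ coherently in $d_1<m$ points. We conclude by $(*)$.

\medskip\noindent\emph{Case 3: there is neither.} Then $\nu\le u-m<m$. As $\nu<u$, some Scharlemann face in $N$ has no edge crossed by $\sigma$. Two of its edges form an essential curve in $\partial N$. The complement of these two edges and of the two disks of $\partial N\cap N(K)$ is an annulus which contains $\sigma$.

The other edges are properly embedded arcs in this annulus, and $\sigma$ crosses them coherently. So it crosses a separating edge at most once, and only before or after all its crossings with spanning edges. It crosses the spanning edges in cyclic order, and thus spirals around the annulus. There are $p-\nu$ subarcs of edges between successive turns of the spiral, and each is parallel to the next. Extended by ghosts of $\Sigma$, they become the $p-\nu$ edges of $\partial N'$ which join the two ends of $x'$. These edges are therefore mutually parallel in $\partial N'\cap M$. They are essential in $F$, because $\partial N'$ has no monogon.

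Let $E$ be one of them. A neighbourhood of the rectangle containing them is a regular neighbourhood $N(E)$, and $F-N(E)$ is $F$ cut along $p-\nu$ arcs. Its Euler characteristic is $m-\nu>0$, so it has a disk component. This disk meets some meridian of $K$ in $\partial(M-N(E))$ coherently and non-trivially, so its boundary is non-separating. Cutting $M-N(E)$ along it leaves a submanifold $Y\subset M$ bounded by a torus.

This torus is not parallel to $\partial M$: otherwise $E$ would be homotopic into $\partial M$, which is impossible for an essential arc of the essential surface $F$. As $M$ is hyperbolic, $Y$ is a solid torus or a knot exterior contained in a ball. In the second case we can replace $Y$ by a solid torus without changing $M$. So $M$ is obtained by attaching a $2$-handle to a genus two handlebody. Thus $K_\gamma$ has tunnel number one, and Theorem \ref{recog}(ii) completes the proof of Theorem \ref{main}. \qed

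\section{Proof of Theorem 1.2 and Corollary 1.3}

We use Berge's list in the form given in \cite{Ra} and \cite[Section 1.2]{Gr}. Families I and II consist of the torus knots and cable knots in the list; their parameters have a representative with $k\mid p\pm1$. A knot of families III--VI with parameter $(p,k)$ is a $1$-bridge braid of winding number $k$ in an unknotted solid torus, on which $p$-surgery gives a solid torus.

By \cite{Ga90} (see also \cite[Section 2]{HLV}), such a knot is the closure of a braid
\[(\sigma_b\cdots\sigma_1)(\sigma_{k-1}\cdots\sigma_1)^{\ell},\qquad 1\le b\le k-2,\]
and $p=\ell k+b$ or $\ell k+b+1$. Thus $\ell=\lfloor p/k\rfloor$. The braid is positive, so $2g-1=(k-1)\ell+b-k$. By \cite{Gr}, every knot with the same parameter has the same genus. Hence, for such a knot,
\begin{equation}\label{genus}
m\ \ge\ k+\lfloor p/k\rfloor\ >\ k .
\end{equation}
Let $k^*$ be the least positive integer with $kk^*\equiv\pm1\pmod p$. One of $d_1,d_2$ is at most $k$, and the other is $k^*$. So Theorem \ref{main} applies as soon as $k^*<m$ or $k^*\le2m-6$.

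\begin{proof}[Proof of Theorem \ref{families}]
(III) Here $p$ divides $(2k-\varepsilon)(k+\varepsilon)=k(2k+\varepsilon)-1$, so $k^*\le2k+\varepsilon$. By \eqref{genus}, $m\ge k+2e-1$, so $2m-6\ge2k+4e-8$. This suffices unless $e=2$ and $\varepsilon=1$. In that case $k^*\le p-(2k+1)=2k-3\le2m-6$.

(IV) Here $p$ divides $(k-\varepsilon)(2k+\varepsilon)=k(2k-\varepsilon)-1$, and $e$ is odd. If $e\ge5$, then $m\ge k+4$ and $k^*\le2k+1\le2m-6$. If $e=3$, then $k^*\le p-(2k-\varepsilon)=k-2\varepsilon$, which is less than $m$ by \eqref{genus}.

(V) Here $p$ divides $(k+\varepsilon)^2=k(k+2\varepsilon)+1$. So $k^*\le k+2\varepsilon$, which is less than $m$ by \eqref{genus}, since $e\ge3$.

(VI) Here $2p\equiv\pm1\pmod k$. So $k^*\le2\lfloor p/k\rfloor+1\le2m-2k+1\le2m-6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Case (V) contains the parameters $(9A,3A-1)$ for all $A\ge2$. They have $d_1=3A-1$ and $d_2=3A+1$, neither of which divides $p\pm1$. So their Berge knots are hyperbolic. It remains to see that the families other than I and II contain $O(n)$ parameters with $p\le n$.

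In families III--V, the integers $k,e,\varepsilon$ determine $\pm p$ modulo $k^2$, and there are $O(k^{1/2})$ choices of $e$ for each $k$. So the values $k\le10\sqrt n$ contribute $O\bigl(\sum k^{1/2}(n/k^2+1)\bigr)=O(n)$ parameters. Now let $k>10\sqrt n$. We may assume $A\ge2$, since otherwise $k\mid p\pm1$. The value of $p$ displayed in Theorem \ref{families} is then less than $\frac34k^2$, so it is the only one which can be at most $n$. This forces $Ae^2=O(n)$, which leaves $O(n)$ choices. The parameters of families VII and VIII solve $k^2+k+1\equiv0$ or $k^2-k-1\equiv0\pmod p$. They correspond to ideals of norm at most $n$ in two quadratic fields, so there are $O(n)$ of them. The sporadic families contribute $O(\sqrt n)$.

(ii) If $p\ge4g-1$ then $d_2\le p/2<m$. So for $g\le10$ we may assume $p\le38$.

The parameters of families I and II satisfy $d_2<m$. Indeed, for the $(a,b)$-torus knot we have $\{d_1,d_2\}=\{a,b\}$, possibly after reduction modulo $p$, and $m\ge a+b-1$. For its cables with $p=4ab\pm1$ we have $\{d_1,d_2\}=\{2a,2b\}$ and $m\ge2a+2b$.

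The other parameters in Berge's list with $p\le38$ are $(31,12)$ and the following, which all occur in families III--V:
\[
\begin{array}{c|cccccccccc}
p&18&19&27&30&31&32&34&36&37&37\\
k&5&7&8&7&7&5&9&11&8&10\\ \hline
k^*&7&8&10&13&9&13&15&13&14&11\\
k+\lfloor p/k\rfloor&8&9&11&11&11&11&12&14&12&13
\end{array}
\]
By \eqref{genus}, each column satisfies $k^*<m$ or $k^*\le2m-6$. Finally, the Berge knot with parameter $(31,12)$, which lies in family VIII, has genus $11$.
\end{proof}

\end{document}
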